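\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\CH}{\mathcal H}\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\jx}{\langle x\rangle}\newcommand{\vt}{\vartheta}
\newcommand{\bG}{\mathbf G}\newcommand{\bC}{\mathbf C}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\dv}{div}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}
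\numberwithin{equation}{section}
\title{\bfseries Almost sharp Strichartz inequalities and nonlinear Schr\"odinger equations with subcritical Gaussian potential on full space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the renormalized Anderson Hamiltonian on $\R^d$, $d\ge3$, satisfies the $L^{2(d+2)/d}$ Strichartz inequality and the uniform Sobolev inequality of the Laplacian, up to an arbitrarily small loss of derivatives and an arbitrarily small weight. The potential is a fractional Gaussian noise. It may be white noise for $d=3$, and its regularity may be arbitrarily close to the critical value $-2$ for $d\ge4$. We deduce unconditional global well-posedness of the defocusing nonlinear Schr\"odinger equation for every energy subcritical power. The inequalities hold far beyond the time on which the flow is close to the free one. They follow from an induction on scales in which the resolvent inequality yields Gaussian concentration, concentration yields diffusion, and diffusion restores the inequality at the next scale.
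\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+u\xi+|u|^{m-1}u
\end{equation}
on $\R^d$ with $d\ge3$. Given a white noise $w$, the potential is
\[
\xi=(1-\Delta)^{-\beta/2}w,\qquad \beta\ge0,\qquad a:=2+\beta-\tfrac d2\in(0,1).
\]
Its local H\"older regularity is just below $-2+a$. The product $u\xi$ is singular since $a<1$, and $a>0$ is the subcriticality condition of singular SPDEs. White noise on $\R^3$ corresponds to $a=\frac12$, while every $a\in(0,1)$ occurs when $d\ge4$. With $\xi_\eps=e^{\eps^2\Delta}\xi$ and suitable diverging constants $c_\eps$, the operators $\CH_\eps=-\Delta+\xi_\eps-c_\eps$ converge to a self-adjoint operator $\CH$, the Anderson Hamiltonian. See \cite{HsL,MvZ,FMM} and Appendix \ref{AppB}.

The study of \eqref{NLS} began with Debussche and Weber \cite{DW} on $\T^2$, and all powers are now covered for white noise on $\R^2$ \cite{DRTV,MZ}. The three dimensional torus is considered in \cite{GUZ,Zac,DJZ}. The closest work is that of Mouzard and Zachhuber \cite{MZ}. For white noise on $\R^3$, they construct energy solutions and prove $L^p_tL^q_x$ Strichartz inequalities with a loss of $\frac3{2p}$ derivatives, that is $\frac9{20}$ for $L^{10/3}$. This gives uniqueness for a class of Hartree equations but leaves it open for \eqref{NLS}. In the general subcritical regime, the operator and its heat flow are constructed in \cite{MvZ,FMM}, and we know of no Strichartz inequality in the literature.

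The inequalities of \cite{Zac,DJZ,MZ} come from a comparison with the free flow on short intervals, and this method has a natural limit. A wave of frequency $N$ is expected to be scattered after the kinetic time $N^{-2+2a}$, so the best loss one can hope for in this way is $\frac{2-2a}p$. For white noise on $\R^3$, this is the loss $\frac1p$ of Burq, G\'erard and Tzvetkov \cite{BGT}. As $a\to0$, it is no better than the Sobolev embedding. Our main result is that no fixed loss is needed. Set
\[
q_0=\tfrac{2(d+2)}d,\qquad q_1=\tfrac{2(d+1)}{d-1},\qquad q_*=\tfrac{2d}{d-2}.
\]

\begin{thmA}
Almost surely, for every $\kappa>0$ and $2\le q<q_0$,
\begin{align}
\|\jx^{-\kappa}e^{-it\CH}f\|_{L^{q_0}([0,1]\times\R^d)}&\lesssim\|\la\CH\ra^\kappa f\|_{L^2},\label{Str}\\
\|\jx^{-\kappa}e^{-it\CH}f\|_{L^{q}([0,1]\times\R^d)}&\lesssim\|f\|_{L^2},\label{Str0}\\
\|\jx^{-\kappa}(\CH-z)^{-1}\jx^{-\kappa}\|_{L^{q_*'}\to L^{q_*}}&\lesssim|z|^\kappa\qquad\text{for }|\im z|\ge1.\label{KRS}
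\end{align}
\end{thmA}

For the Laplacian and $\kappa=0$, \eqref{Str} is the scale invariant inequality of Strichartz and \eqref{KRS} is that of Kenig, Ruiz and Sogge \cite{KRS}. Interpolation gives \eqref{Str} in $L^p_tL^q_x$ for all Strichartz pairs with $p\ge q$.

Since $\CH$ is not bounded from below, the nonlinear equation is posed for localized data, as in \cite{MZ}. For $0<\mu\le1$, we define the space $\CD_\mu$ and the energy by
\[
\|u\|_{\CD_\mu}=\|\la\CH\ra^{1/2}u\|_{L^2}+\|\jx^\mu u\|_{L^2},\qquad \CE(u)=\tfrac12\la u,\CH u\ra+\tfrac1{m+1}\|u\|_{L^{m+1}}^{m+1}.
\]

\begin{thmB}
Let $1<m<\frac{d+2}{d-2}$ and $0<\mu\le1$. Almost surely, for every $u_0\in\CD_\mu$, \eqref{NLS} has a unique solution $u\in C(\R,L^2)\cap L^\infty_{\rm loc}(\R,\CD_\mu)$. It conserves mass and energy, and is continuous in time with values in $D(|\CH|^{1/2})$. For each $T$, the map $u_0\mapsto u$ is Lipschitz from $L^2$ to $C([-T,T],L^2)$ on bounded subsets of $\CD_\mu$.
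\end{thmB}

This solution is also the limit of the solutions of the regularized equations, see Section \ref{SecU}. We do not treat the pairs with $p<q$, the energy critical power, or noises rougher than white noise on $\R^3$.

\medskip

Let us explain the proof of Theorem A. After rescaling the frequency $N$ to one, the disorder has strength $\lambda=N^{-a}$. We must control the resolvent $G(E+i\eta)$ from the kinetic scale $\eta=\lambda^2$ down to $\eta=N^{-2}=\lambda^{2/a}$, an arbitrarily large power of $\lambda$. We divide $\eta$ by a small power $M$ of $N$ at each step, and a step has three parts.

\emph{(i)} The inequality \eqref{KRS} at scale $\eta$ holds at scale $\eta/M$ with a loss $M$. Subcriticality means that the Cameron--Martin space of $\xi$ embeds in $L^p$ for some $p>\frac d2$. Together, these facts make the resolvent a Lipschitz function of the whole noise in operator norm, with a relative constant which is a negative power of $N$.

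\emph{(ii)} This concentration allows us to view a small independent part of the noise as a source of isotropic scattering. We show that every wave, and not only a typical one, spreads like a random walk when observed on cubes whose side is the diffusion length.

\emph{(iii)} On these cubes the Strichartz inequality is a discrete statement, and its entropy is small enough for a union bound. We combine it with the inequality at scale $\eta$ inside each cube, and the loss $M$ disappears.

Several tools come from the theory of weak disorder, where diffusion slightly beyond the kinetic time was first proved by Erd\H os, Salmhofer and Yau \cite{ESY}. From Black, Drogin and Hern\'andez \cite{BDH1,BDH2} we take the use of the noncommutative Khintchine inequality at the kinetic scale. We also follow them in using $L^p\to L^q$ bounds and concentration to derive a random walk equation, of a type introduced in \cite{EKYY}. The Brownian flow along characteristics is that of von Soosten and Warzel \cite{vSW}. On the lattice, delocalization far beyond the kinetic scale was recently obtained in \cite{OAI} and by Yang and Yin \cite{YY}, by multiscale arguments based on entries of the Green function. We do not use these results. The exponential transform goes back to Hairer and Labb\'e \cite{HL}. We choose it here as the solution of a nonlinear equation, which avoids any expansion. The only input from singular SPDEs is the convergence of the Dirichlet operators, due to Matsuda and van Zuijlen \cite{MvZ}.

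\medskip

Section \ref{SecE} constructs energy solutions. Section \ref{SecK} sets up the induction and treats the kinetic scale, and Section \ref{SecD} contains the induction step. Theorems A and B are proved in Sections \ref{SecS} and \ref{SecU}. The two appendices, on the exponential transform and the construction of $\CH$, depend only on the notation of Section \ref{SecSet}. We write $\|\cdot\|$ for the $L^2$ norm and its operator norm, and $\|\cdot\|_{p\to q}$ for the norm from $L^p$ to $L^q$.

\section{Existence of energy solutions}\label{SecE}

For dyadic $N\ge2$ let $P_N=\one_{[N^2,4N^2)}(|\CH|)$, and let $P_1=\one_{[0,4)}(|\CH|)$. By Proposition \ref{PropH}, for each $\kappa>0$ there is a finite random $A$ such that
\begin{equation}\label{Sob}
\|\jx^{-\kappa}P_{\le N}\|_{2\to\infty}\le AN^{d/2},\qquad\|\jx^{-\kappa}u\|_{q_*}\le A\|\la\CH\ra^{1/2}u\|.
\end{equation}
The same bounds hold for $\CH_\eps$ with a tight family of constants $A_\eps$, and $\CH_\eps\ge-A_\eps\jx^\kappa$. As $m+1<q_*$, we can fix $\kappa<\mu$ so small that $\|\jx^\kappa u\|_{m+1}\lesssim\|u\|^\theta\|u\|_{\CD_\mu}^{1-\theta}$ for some $\theta>0$. Thus $F(u)=|u|^{m-1}u$ lies in the dual of $D(|\CH|^{1/2})$ when $u\in\CD_\mu$.

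\begin{definition}
An energy solution on an interval $I$ is a function $u\in C(I,L^2)\cap L^\infty_{\rm loc}(I,\CD_\mu)$ such that $i\frac{d}{dt}\la g,u\ra=\la\CH g,u\ra+\la g,F(u)\ra$ for all $g\in D(\CH)$.
\end{definition}

For $\eps>0$ the potential is smooth and $O(\jx^\kappa)$. Truncation and compactness then give, for data in $H^1\cap\jx^{-\mu}L^2$, a global solution which is locally bounded in this space, conserves mass and satisfies $\CE_\eps(u(t))\le\CE_\eps(u(0))$. We call it a regularized solution.

Call a sequence $\eps_n\to0$ good for a realization of the noise if $A_{\eps_n}$ is bounded, $\CH_{\eps_n}\to\CH$ in the strong resolvent sense, and the Dirichlet operators on all cubes $(-k,k)^d$ converge in the norm resolvent sense. Good sequences exist almost surely, by Appendix \ref{AppB} and Fatou's lemma. We write $\CH_n,\CE_n$ along the sequence, and $\mathfrak q_n(u)=\la u,\CH_nu\ra$.

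\begin{proposition}\label{PropE}
Let $(\eps_n)$ be good.

(i) Every $u_0\in\CD_\mu$ is the $L^2$ limit of functions $u_{0,n}\in H^1$ with $\|\jx^\mu u_{0,n}\|\lesssim\|\jx^\mu u_0\|$ and $\CE_n(u_{0,n})\to\CE(u_0)$.

(ii) Let $u_n$ be regularized solutions with $\CE_n(u_n(0))$ and $\|\jx^\mu u_n(0)\|$ bounded. A subsequence converges in $C([-T,T],L^2)$, for all $T$, to an energy solution $u$ with $\CE(u(t))\le\limsup\CE_n(u_n(0))$.
\end{proposition}

\begin{proof}
Let $\phi=\jx^\mu$. For large $C$, the operator $B=\CH_n+\phi^2+C$ satisfies $B\ge1+\phi^2/2$. Hence
$\re\la\phi^2u,Bu\ra=\la\phi u,B\phi u\ra-\|u\nabla\phi\|^2\ge\frac12\|\phi^2u\|^2$. This gives $\|\la\CH_n\ra u\|\lesssim\|Bu\|$, and operator monotonicity of the square root yields
\begin{equation}\label{coer}
\|\la\CH_n\ra^{1/2}u\|^2\lesssim\mathfrak q_n(u)+C\|\phi u\|^2.
\end{equation}
The current $j=\im(\bar u\nabla u)$ satisfies $\int|j|^2/|u|^2=\mathfrak q_n(u)-\mathfrak q_n(|u|)$. Since $|\nabla\phi|\le1$,
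\begin{equation}\label{cur}
|\im\la\phi^2u,\CH_nu\ra|=\Big|\int\nabla\phi^2\cdot j\Big|\le2\|\phi u\|\big(\mathfrak q_n(u)+C\|\phi u\|^2\big)^{1/2}.
\end{equation}

(i) Let $v=(1+i\delta\CH_n)^{-1}u_0$, so that $\mathfrak q_n(v)\le\|u_0\|^2/\delta$. Testing its equation against $\phi^2v$ and using \eqref{cur} gives $\|\phi v\|\lesssim\|\phi u_0\|$ for small $\delta$. As $n\to\infty$ and then $\delta\to0$, we have $v\to u_0$ and $\mathfrak q_n(v)\to\la u_0,\CH u_0\ra$. Take a diagonal sequence. It converges in $L^{m+1}$ by \eqref{coer}, \eqref{Sob} and interpolation.

(ii) The energy inequality, \eqref{cur} and Gronwall's lemma bound $\|\phi u_n(t)\|$ on $[-T,T]$. Then \eqref{coer} bounds $\|\la\CH_n\ra^{1/2}u_n(t)\|$, and the equation gives $\|u_n(t)-u_n(s)\|^2\lesssim|t-s|$. By the IMS formula, $\mathfrak q_n(\chi u_n(t))$ is bounded for smooth cutoffs $\chi$. The Dirichlet resolvents are compact and converge in norm, so $(u_n(t))$ is relatively compact in $L^2$. Ascoli's theorem gives a limit $u$, which is bounded in $\CD_\mu$ by lower semicontinuity. We pass to the limit in the equation tested against $(\CH_n+i)^{-1}g$, using \eqref{Sob} and interpolation for the nonlinear term. Finally, with $v=(1+i\delta\CH_n)^{-1}u(t)$,
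\[
\mathfrak q_n(u_n(t))\ge2\re\la\CH_nv,u_n(t)\ra-\mathfrak q_n(v)-C\|\jx^{\kappa/2}(u_n(t)-v)\|^2.
\]
The right side tends to $\la u(t),\CH u(t)\ra$ as $n\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Resolvent bounds and the kinetic scale}\label{SecK}

\subsection{Setting}\label{SecSet}

Let $N$ be large, $\lambda=N^{-a}$, and $\T=\R^d/(L\mathbb Z)^d$ with $L=N^\ell$ for a fixed $\ell\ge10$. Schwartz functions are periodized without mention. A field with density $S$ is $V=S^{1/2}(D)w$, where $w$ is now a white noise on $\T$. The field $N^{-2}\xi_\eps(\cdot/N)$ has density
\[
S_0(\zeta)=\lambda^2(N^{-2}+|\zeta|^2)^{-\beta}e^{-2\eps^2N^2|\zeta|^2}.
\]
An event is \emph{likely} if its complement has probability $O(N^{-k})$ for all $k$. We write $Z\prec B$, or $Z=O_\prec(B)$, if $|Z|\le N^\kappa B$ is likely for each $\kappa>0$. We call $Z$ \emph{negligible} if $Z\prec N^{-k}$ for all $k$. These bounds are uniform in $\eps$ and in the other parameters. They pass to expectations of polynomially bounded quantities. By a net argument, they hold simultaneously for all spectral parameters and points of $\T$.

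For $S\le S_0$, Proposition \ref{PropX} provides a renormalization constant $e(V)$. Fix a radial $\hat c\in C_c^\infty(\{|\zeta|<20\})$ with $0\le\hat c\le1$ and $\hat c=1$ for $|\zeta|\le10$. We call $H=-\Delta+V-e$ \emph{admissible} if $\eps\le N^{-2}$, the density of $V$ is $S_0-s\hat c^2$ with $0\le s=o(\lambda^2)$, and $e$ is a constant with $|e-e(V)|\prec\lambda$. Removing an independent field of density $o(\lambda^2)\hat c^2$ preserves this class.

Write $G(z)=(H-z)^{-1}$, $J=G(-1)$, $J_0=(1-\Delta)^{-1}$, and $G_{\rm fr}$ for the free resolvent. The energy $E$ always ranges over an arbitrary compact subset of $(\frac12,5)$. The multiplier $\Lambda=1-(E+1)J_0$ measures the distance to the sphere $|\zeta|^2=E$. Proposition \ref{PropX} gives, for $q_*'\le s\le q_*$ and bounded $z$,
\begin{gather}
\|J-J_0\|_{s\to s}\prec\lambda,\qquad\|J^{1/2}\|_{2\to q_*}\prec1,\qquad\Tr J^d\prec L^d,\label{J}\\
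|\la u,[\phi,H]v\ra|\prec\|\nabla\phi\|_\infty\big(\|J^{-1/2}u\|\|v\|+\|u\|\|J^{-1/2}v\|\big),\label{form}\\
\|\Lambda u\|\prec\|(H-z)u\|+(\lambda+|z-E|)\|u\|.\label{shell}
\end{gather}
The last bound follows from $\Lambda=J(H-z)+(z+1)J-(E+1)J_0$. Let $Q$ be a smooth real radial Fourier multiplier, equal to $1$ for $|\zeta|\le3$ and to $0$ for $|\zeta|\ge4$. Let $f_x=Q\delta_x$, and note that $\|(1-Q)u\|\lesssim\|\Lambda u\|$.

Finally, let $\bG_\eta=(H-i\partial_t-i\eta)^{-1}$ on $L^2(\R\times\T)$. It acts as $G(\omega+i\eta)$ on the mode $e^{-i\omega t}$. The first scale and the diffusion length are
\[
\eta_0=\lambda^2/\log N,\qquad r(\eta)=(\eta_0\eta)^{-1/2}.
\]

\begin{proposition}\label{Main}
Let $0<\tau<1-a$. There is $\gamma>0$ with the following property. Let $\delta>0$ be small enough, $M=\lfloor N^\delta\rfloor$, and $\eta=\eta_0M^{-j}\ge N^{-2+\tau}$ for an integer $j\ge0$. Then, for every admissible $H$ and every $\kappa>0$:
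\begin{itemize}
\item[(D)] $\E\la g,G(E+i\eta')g\ra=\la g,G_{\rm fr}(E+i0)g\ra_{\R^d}+O(N^{-\gamma})$ for $\eta\le\eta'\le\lambda$ and $g$ in a bounded set of Schwartz functions.
\item[(U)] $\|\one_AG(E+i\eta')\one_B\|$ is negligible for $\eta\le\eta'\le1$ and ${\rm dist}(A,B)\ge N^\kappa r(\eta')$.
\item[(L)] $\eta\,\E\|\one_{|x|\le N^{-\kappa}r(\eta)}G(E+i\eta)f_0\|^2\to0$.
\item[(R)] $\|G(E+i\eta)\|_{2\to q_*}\prec\eta^{-1/2}$ and $\|G(E+i\eta)\|_{2\to q_1}\prec\lambda^{\frac1{d+1}}\eta^{-\frac{d+2}{2d+2}}$.
\item[(S)] $\|\bG_\eta\|_{2\to q_0}\prec\eta^{-1/2}$ on functions whose time frequencies lie in a fixed compact subset of $(\frac12,5)$.
\end{itemize}
\end{proposition}

The proof is an induction on $j$, with a number of steps bounded independently of $N$. We shall use that (R) implies
\begin{equation}\label{apriori}
\|G(E+i\eta')\|_{q_*'\to q_*}\prec1+\eta/\eta'\qquad\text{for all }\eta'>0.
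\end{equation}
Indeed, (R) gives $\|\one_I(H)\|_{2\to q_*}^2\prec\eta$ for intervals $I$ of length $\eta$ in a fixed neighbourhood of $E$. Sum over these intervals, and use \eqref{J} for the rest of the spectrum.

\subsection{Concentration and the self-energy}

For a real radial Schwartz function $b$, let $b_y$ be multiplication by $b(\cdot-y)$, and define
\[
\CS[Z]=\int_\T b_yZb_y\,dy=|\T|^{-1}\sum_\zeta\hat b(\zeta)^2e^{i\zeta x}Ze^{-i\zeta x}.
\]
This is $\E[VZV]$ for deterministic $Z$ and $V=b*w$.

\begin{lemma}\label{LemC}
Let $H$ be admissible and $z=E+i\eta$ with $N^{-2+\tau}\le\eta\le\lambda$. Suppose that $G=G(z)$ satisfies $\|G\|_{q_*'\to q_*}\prec K$, where $K$ is a small positive power of $N$. Let $\vt=K^CN^{-a\tau/2}$, where $C$ denotes constants depending only on $d$ and $a$.

(i) Let $\|g\|_{q_*'},\|g'\|_{q_*'},\|W\|\le1$. On a likely event which does not depend on $g,g',W$, the variables $\la g,Gg'\ra$, $\eta\la g,GWG^*g'\ra$ and $\eta\|WG\|$ are $\vt$-Lipschitz under shifts of $w$ by elements of $L^2$. In particular they equal their expectations up to $O_\prec(\vt)$. The two resolvents may have different energies.

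(ii) Suppose that $\hat b$ is supported in $|\zeta|\le20K$ and $|\partial^\alpha\hat b|\lesssim_\alpha K^{C+|\alpha|}$. Let $\sigma(z)=\E\la g_E,Gg_E\ra$ with $g_E=be^{i\sqrt Ex_1}$. Then $\im\sigma\ge0$ and, simultaneously for all $u,v$,
\begin{equation}\label{self}
|\la u,(\CS[G]-\sigma)v\ra|\prec\vt\|u\|\|v\|+K^C\big(\|\Lambda u\|\|v\|+\|u\|\|\Lambda v\|\big).
\end{equation}

(iii) Suppose also that $H=H'+V''$, where $V''$ is independent of $H'$ and has density $t\hat b^2$ with $t\lesssim\min(K\eta,\lambda^2)$. Let $G'=(H'-z-t\sigma)^{-1}$. If $g$ is a Schwartz function with $\|G'g\|\prec K\eta^{-1/2}$, then $\E\la g,(G-G')g\ra\prec\vt$.
\end{lemma}

\begin{proof}
(i) Let $\mathcal X$ have the norm $\eta^{1/2}\|u\|+\|u\|_{q_*}$. The identity $G^*G=\im G/\eta$ gives $\|G\|_{\mathcal X^*\to\mathcal X}\prec K$. A shift of $w$ by $k$ changes $V$ by $h=S^{1/2}(D)k$. With $p=\frac d{2-a}$ we have $\frac1p=\frac12-\frac\beta d$, so the Sobolev embedding gives
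\begin{equation}\label{CM}
\|h\|_p\lesssim\lambda\|k\|.
\end{equation}
By H\"older's inequality, $\|h\|_{\mathcal X\to\mathcal X^*}\le\eta^{-a/2}\|h\|_p\lesssim N^{-a\tau/2}\|k\|$. The two resolvents differ by $Gh\widetilde G$. If both noises lie in the event $\|G\|_{\mathcal X^*\to\mathcal X}\le K^2$, this difference has norm at most $\vt\|k\|$ from $\mathcal X^*$ to $\mathcal X$. Lemma \ref{Borell} concludes.

(ii) We have $\int\|b_yu\|_{q_*'}^2dy\lesssim K^C\|u\|^2$, hence $\|\CS[G]\|\prec K^C$. We may therefore replace $u,v$ by $Qu,Qv$. Then $G$ may be replaced by $\widetilde QG\widetilde Q$, where $\widetilde Q$ is a smooth cutoff to frequencies $O(K)$. By (i), the kernel of $\widetilde Q(G-\E G)\widetilde Q$ is $O_\prec(\vt)$. The map $\CS$ multiplies kernels by $(b*b)(x-y)$, so Schur's test gives $\|Q\CS[G-\E G]Q\|\prec\vt$.

By stationarity, $\CS[\E G]$ is the Fourier multiplier with symbol $\E\la be^{i\zeta x},Gbe^{i\zeta x}\ra$. This symbol is $K^C$-Lipschitz. It is radial up to a negligible error by Lemma \ref{Loc}(iii). For $|\zeta|\le4$, it thus differs from $\sigma$ by $O(K^C|\Lambda(\zeta)|)$ plus a negligible term.

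(iii) We have $G=G'-G'(V''+t\sigma)G$. Gaussian integration by parts in $V''$ gives
\begin{equation}\label{sub}
\E[G\,|\,H']=G'+t\,\E\big[G'(\CS[G]-\sigma)G\,|\,H'\big].
\end{equation}
Apply \eqref{self} to $u=G'^*g$ and $v=Gg$. Since $\|V''\|_\infty\prec K^C\lambda$, the bound \eqref{shell} holds for $H'$ up to a factor $K^C$. Hence $\|\Lambda u\|+\|\Lambda v\|\prec K^C(1+\lambda\eta^{-1/2})\le\vt\eta^{-1/2}$, and the claim follows.
\end{proof}

\subsection{The kinetic scale}

We prove Proposition \ref{Main} for $j=0$. Let $S$ be the density of $V$. Let $\chi_K$ be a smooth radial cutoff, equal to $1$ for $K^{-1}\le|\zeta|\le K$ and supported in $(2K)^{-1}\le|\zeta|\le2K$. By convention $\chi_1=0$.

\begin{lemma}\label{LemK}
Let $V'$ have density $S'=S(1-\chi_K^2)$ with $1\le K\le N$, and let $J'=(-\Delta+V'-e(V')+1)^{-1}$. For $\eta_0\le\eta\le1$ and $\Theta=(|\Lambda|+\eta)^{1/2}$,
\[
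\|\Theta^{-1}(J'-J_0)\Theta^{-1}\|\prec K^{-a/2}\lambda\eta^{-1/2}+\lambda.
\]
\end{lemma}

\begin{proof}
Computing the variance gives $\|J_0V'\|_\infty\prec\lambda K^{-a}$. By Proposition \ref{PropX}, $J'-J_0=-J_0V'J_0+O_\prec(\lambda^2K^{-a})$, and this remainder is acceptable. The operator $Z=\Theta^{-1}J_0V'J_0\Theta^{-1}$ is a self-adjoint Gaussian series. The noncommutative Khintchine inequality \cite{Buc} states that $\E\Tr Z^{2k}\le C_k\Tr(\E Z^2)^k$. Here $\E Z^2$ has the symbol
\[
\psi(\zeta)\,|\T|^{-1}\sum_{\zeta'}S'(\zeta-\zeta')\psi(\zeta'),\qquad\psi=\la\zeta\ra^{-4}\Theta^{-2}.
\]
Recall that $2\beta=d-4+2a<d-2$. The normalized sum is therefore $O(\lambda^2\log N)$ for all $\zeta$. For $|\zeta|\le4$, the terms with $|\zeta-\zeta'|\le K^{-1}$ gain a factor $K^{-1}$, and those with $|\zeta-\zeta'|\ge K$ gain $K^{-2a}$. The symbol is thus $O\big(\la\zeta\ra^{-4}\lambda^2(1+K^{-a}/\eta)\log N\big)$. Take $k$ large.
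\end{proof}

We have $1+(z+1)G=(1-(z+1)J)^{-1}$, and $\Theta^{-2}(1-(z+1)J_0)$ is bounded with bounded inverse. Whenever the norm $\nu$ in Lemma \ref{LemK} is small, a Neumann series gives for the corresponding resolvent
\begin{equation}\label{Neu}
\|\Theta G'\Theta\|\lesssim1,\qquad\|\Theta(G'-G_{\rm fr})\Theta\|\lesssim\nu.
\end{equation}

\emph{Proof of (U), (L), (R), (S).} Since $r(\eta')\ge1/\eta'$ for $\eta'\ge\eta_0$, (U) follows from Lemma \ref{Loc}. For the rest we may assume $e=e(V)$, after shifting $E$. With $K=1$, \eqref{Neu} applies to $G_1=G(z_1)$ with $z_1=E+iN^\kappa\lambda^2$. The identity $G=G_1+(z-z_1)G_1^2+(z-z_1)^2G_1GG_1$ then gives $\|\Theta G\Theta\|\prec1$ at $\eta=\eta_0$.

Let $\eta_0\le b\lesssim1$. If $\hat u$ is supported in $||\zeta|^2-E|\le b$, the Stein--Tomas theorem and the trace theorem give
\[
\|u\|_{q_1}+\|u\|_{q_*}\lesssim b^{1/2}\|u\|,\qquad\|\one_{|x|\le s}u\|\lesssim(bs)^{1/2}\|u\|.
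\]
If the space-time spectrum of $u$ lies in $||\zeta|^2-\omega|\le b$ with $|\zeta|\le4$, the Strichartz inequality gives $\|u\|_{q_0}\lesssim b^{1/2}\|u\|$. These bounds hold on $\T$, because a band-limited cutoff at scale $L$ thickens the supports by only $O(1/L)$.

Summing over dyadic $b$ gives $\|Qu\|_q\prec\|\Theta u\|$ for the three exponents, and $\|\one_{|x|\le s}u\|\prec s^{1/2}\|\Theta u\|$ for $s\ge1$. As $\|\Theta^{-1}f_0\|\prec1$, this proves (L). For (R) and (S), let $v=(z+1)Gf$, so that $\|\Theta v\|\prec\eta_0^{-1/2}\|f\|$. Write $Gf=Jf+JQv+J(1-Q)v$ and use \eqref{J}, together with Bernstein's inequality in time for (S).

\emph{Proof of (D).} Split $V=V'+V''$ with $V'$ as in Lemma \ref{LemK}. Apply Lemma \ref{LemC}(iii) with $t=\lambda^2$ and $\hat b=\lambda^{-1}S^{1/2}\chi_K$. We choose for $K$ a power of $N$ so small that $\vt\le K^{-1}$. The hypothesis on $G$ is \eqref{apriori}. Since $\im\sigma\ge0$ and $|t\sigma|+|e-e(V')|\prec K^C\lambda$, the bounds \eqref{Neu} apply to $G'$ with $\nu\prec K^{-a/2}$. They give the hypothesis on $G'$, and show that $\la g,G'g\ra$ is within $O_\prec(K^{-a/2})$ of its free value. The free value is Lipschitz in the spectral parameter up to the real axis, apart from a negligible periodization error. This proves (D) for some $\gamma\in(0,a\tau/4)$ which does not depend on $\delta$.

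\section{Diffusion and propagation of the bounds}\label{SecD}

Assume Proposition \ref{Main} at the scale $\eta$ for all admissible operators, with $\eta/M\ge N^{-2+\tau}$. Let $\eta/M\le\eta'\le\eta$ and $r=r(\eta)$. By \eqref{apriori}, Lemma \ref{LemC} applies at the scale $\eta'$ with $K=M$, and we take $b=c$. In this section $\vt$ stands for $M^CN^{-\gamma}$, where $C=C(d,a)$ may grow from line to line. We choose $\delta$ so small that $\vt\le N^{-\gamma/2}$ throughout.

Let $\sigma_0=\la g_E,G_{\rm fr}(E+i0)g_E\ra$. Both $\hat g_E$ and $\hat f_0$ equal $1$ on the sphere $|\zeta|^2=E$. Hence
\[
\rho:=\im\sigma_0=\im\la f_0,G_{\rm fr}(E+i0)f_0\ra\asymp1.
\]

\emph{Proof of (D).} Write $H=H'+V''$ with $t=2\eta/\rho$, so that $H'$ is admissible. Let $z=E+i\eta'$. If $\im\sigma(z)\ge\rho/2$, then $\im(z+t\sigma)\ge\eta$. Lemma \ref{LemC}(iii) and (D) for $H'$ then give (D) for $H$ at $z$, with an additional error $O_\prec(M^CN^{-a\tau/2})=O(N^{-\gamma})$. In particular $\sigma(z)=\sigma_0+o(1)$. The condition on $\im\sigma$ holds at $\eta'=\eta$, hence for all $\eta'$ by continuity.

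\subsection{The flow and the random walk}

Let $t_*=(\eta-\eta')/\rho$. Remove from $H$ an independent field of density $t_*\hat c^2$, and call the result $H_0$. Let $V_t$ be the convolution of $c$ with an independent cylindrical Brownian motion. For $0\le t\le t_*$, set
\[
H_t=H_0+V_t,\qquad z_t=E+i\eta'+(t_*-t)\sigma_0,\qquad\eta_t=\im z_t=\eta-\rho t.
\]
(The first scale $\lambda^2/\log N$ will only appear through $r(\cdot)$ from now on.) Each $H_t$ is admissible, and $H_{t_*}$ has the law of $H$.

To treat weights which depend on time, fix at most $M$ real numbers $\omega_i$ with $|\omega_i|\le\eta$. Let $G=G_t$ be the diagonal matrix with entries $G^i=(H_t-z_t-\omega_i)^{-1}$. The map $\CS$ acts entrywise. By (D), we may use $\sigma_0$ in \eqref{self}. For $\|g\|+\|g\|_{q_*'}\le1$ we have
\begin{equation}\label{off}
\|Gg\|\prec M\eta^{-1/2},\qquad\|\Lambda G\|\prec\vt/\eta,\qquad\|\Lambda Gg\|+\|G(1-Q)g\|\prec\vt\eta^{-1/2}.
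\end{equation}
These follow from \eqref{apriori} and \eqref{shell}, except for the last term. For it, use $G\Lambda=J+G((z+1)J-(E+1)J_0)$, the bound \eqref{J}, and the fact that $(1-Q)/\Lambda$ is a Mikhlin multiplier. The same bounds hold for $G^*$, which is the complex conjugate of $G$. It\^o's formula and \eqref{self} give
\begin{equation}\label{Ito}
dG=-G\,dV\,G+G(\CS[G]-\sigma_0)G\,dt,\qquad\|G(\CS[G]-\sigma_0)G\|\prec\vt\eta^{-2}.
\end{equation}

For a deterministic matrix function $W$ on $\T$, define
\[
\CT_tW(x)=\E(QGWG^*Q)(x,x)=\int\pi_t(y)\circ W(x+y)\,dy,\qquad\pi_t^{ik}(y)=\E\big[G^if_0(y)\,\overline{G^kf_0(y)}\big],
\]
where $\circ$ is the entrywise product. The matrix $\pi_t(y)$ is nonnegative. By (D),
\begin{equation}\label{mass}
\int\pi_t^{ii}=(\rho+O(\vt))/\eta_t.
\end{equation}

\begin{lemma}\label{LemT}
Let $\|W\|_\infty\lesssim1$. Up to errors $O_\prec(\vt/\eta)$,
\[
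\CS[GWG^*]=\CS[QGWG^*Q],\qquad\CT_tW=\sum_{n\ge1}t^{n-1}\CT_0^nW,
\]
and $\|\CS[GWG^*]\|\le\|\CT_tW\|_\infty$ if $W\ge0$.
\end{lemma}

\begin{proof}
The first identity follows from \eqref{off}, the Cauchy--Schwarz inequality and $\int(\|c_yu\|+\|c_yu\|_{q_*'})^2dy\lesssim\|u\|^2$.

If $\hat c$ is replaced by $1$ in the definition of $\CS[Z]$, one obtains the operator ${\rm diag}\,Z$ of multiplication by $Z(x,x)$. Hence $\CS[Z]\le{\rm diag}\,Z$ for $Z\ge0$. Since $\hat c=1$ for $|\zeta|\le8$, we also have $Q\CS[QZQ]Q=Q\,{\rm diag}(QZQ)\,Q$. By Lemma \ref{LemC}(i), ${\rm diag}(QGWG^*Q)=\CT_tW+O_\prec(\vt/\eta)$. This proves the last claim, and also
\begin{equation}\label{diag}
Q\CS[GWG^*]Q=Q(\CT_tW)Q+O_\prec(\vt/\eta).
\end{equation}

Next, $G=G_0-G_0(V_t+t\sigma_0)G$. Gaussian integration by parts gives
\[
\E[GWG^*]=\E\big[G_0(W+t\CS[GWG^*])G^*\big]+t\,\E\big[G_0(\CS[G]-\sigma_0)GWG^*\big].
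\]
Test this on both sides against $f_x$. The last term is $O(\vt/\eta)$ by \eqref{self} and \eqref{off}. In the first term, \eqref{off} and \eqref{diag} allow us to replace $\CS[GWG^*]$ by the deterministic function $\CT_tW$. The identity \eqref{sub}, which holds with $\sigma_0$ in place of $\sigma$, then allows us to replace $G^*f_x$ by $G_0^*f_x$. Both replacements cost $O(\vt/\eta)$, so
\[
\CT_tW=\CT_0(W+t\CT_tW)+O(\vt/\eta).
\]
By \eqref{mass}, each entry of $t\CT_0$ has norm at most $1-\eta_t/2\eta\le1-1/2M$ on $L^\infty$. Sum the Neumann series.
\end{proof}

Tile $\T$ by equal cubes $B$ of side comparable to $r$. Call a matrix function $W\ge0$ \emph{sparse} if
\begin{equation}\label{sparse}
\Big\|\int W\,d\nu\Big\|\lesssim\max_B\nu(B)^{2/d}\qquad\text{for every probability measure $\nu$ on $\T$}.
\end{equation}

\begin{lemma}\label{LemW}
Property (L) holds at the scale $\eta/M$. If $W$ is sparse, then $\|\CT_tW\|_\infty\prec1/\eta$. If $\phi$ is real with $|\phi|\le1$ and $|\nabla\phi|\lesssim1/R$, then
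\[
\CT_t[(\phi-\phi(x))^2](x)\prec\big(r(\eta_t)^2R^{-2}+\vt\big)/\eta_t.
\]
\end{lemma}

\begin{proof}
By (U) and Lemma \ref{Loc}(iii), we may replace $\pi_0$ by its radial average, truncated to $|y|\le N^{\kappa'}r$, for any $\kappa'>0$. The error is negligible, and so are the terms with $n>M^2$ in Lemma \ref{LemT}. The remaining walks do not wind around $\T$.

Given $y_1,\dots,y_n$, let $\nu_y$ be the law of $x+\sum|y_k|\theta_k$, where the $\theta_k$ are independent and uniform on the unit sphere. Then
\[
\CT_0^nW(x)=\int\pi_0(y_1)\circ\dots\circ\pi_0(y_n)\circ\Big(\int W\,d\nu_y\Big)dy.
\]
For $W\ge0$, Schur's product theorem lets us replace the last factor by its norm times the identity. Only the diagonal of $\pi_0$ then remains. Using \eqref{mass}, we obtain
\begin{equation}\label{walk}
\eta\|\CT_tW(x)\|\lesssim\sum_{n\le M^2}\Big(1-\frac{\eta_t}{2\eta}\Big)^{n-1}\max_i\mathbf E_i\Big\|\int W\,d\nu_y\Big\|+\vt,
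\end{equation}
where under $\mathbf E_i$ the $y_k$ are independent with law proportional to $\pi_0^{ii}$.

The second moment of $\nu_y$ about $x$ is at most $nN^{2\kappa'}r^2$. This gives the last claim, since $(\eta/\eta_t)r^2=r(\eta_t)^2$.

Let $s=N^{-\kappa'}r$. By (L), each step has length at least $s$ with probability at least $\frac12$. Outside an event of probability $e^{-n/8}$, at least $n/4$ steps are that long. In that case $|\hat\nu_y(\zeta)|\le e^{-ns^2|\zeta|^2/C}$ for $|\zeta|\le1/s$. Esseen's inequality \cite{Ess} bounds the mass of any ball of radius $s$ by $Cs^d\int_{|\zeta|\le1/s}|\hat\nu_y|$. Therefore
\[
\nu_y(B(x',s'))\lesssim(s'/s)^dn^{-d/2}\qquad\text{for all }x'\text{ and }s'\ge s.
\]
For sparse $W$, the expectation in \eqref{walk} is thus $O(N^{2\kappa'}/n)$, which gives the second claim.

For (L), we may assume $\kappa<\delta/2$. Take $\eta'=\eta/M$, $t=t_*$, $\kappa'=\kappa/4$, and for $W$ the indicator of a ball of radius $N^{-\kappa}M^{1/2}r$. The terms with $n\le MN^{-\kappa}$ contribute at most $MN^{-\kappa}$ to \eqref{walk}. The others contribute $O(MN^{-d\kappa/4})$. Hence $\eta'\CT_{t_*}W\to0$.
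\end{proof}

\subsection{Two bounds in operator norm}

Lemma \ref{LemW} concerns waves emitted from a point. We extend it to all waves by applying It\^o's formula to traces. If $D$ is self-adjoint and $dD=\int B_y\,d\mathsf B(y)+A\,dt$ for a cylindrical Brownian motion $\mathsf B$, the drift of $\Tr D^{2k}$ is
\begin{equation}\label{trace}
2k\Tr(D^{2k-1}A)+k\sum_{\alpha,\alpha'}h(\mu_\alpha,\mu_{\alpha'})\int|\la\psi_\alpha,B_y\psi_{\alpha'}\ra|^2dy,\qquad h(x,y)=\frac{x^{2k-1}-y^{2k-1}}{x-y}\ge0.
\end{equation}
Here $(\mu_\alpha,\psi_\alpha)$ are the eigenvalues and eigenvectors of $D$.

In the next two proofs, expectations are restricted to the likely event $\Tr|H_0+1|^{-d}\le NL^d$, which depends only on $H_0$. On it, $\Tr|G_t|^d\le N^{C_0}(1+\|V_t\|_\infty)^d$. This justifies \eqref{trace} for $k\ge d$, and shows that the complement of any likely event contributes a negligible amount. The exponent $C_0$ may change from line to line but never depends on $k$.

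\begin{lemma}\label{LemO}
If $W$ is sparse, then $\|W^{1/2}G_{t_*}\|^2\prec1/(\eta\eta')$.
\end{lemma}

\begin{proof}
Let $Y=\eta W^{1/2}GW^{1/2}$. Then $\|Y_0\|\lesssim1$ and $\|W^{1/2}G\|^2=\|GW^{1/2}\|^2\le\|Y\|/(\eta\eta_t)$. It suffices to show that $\|Y_{t_*}\|\prec1$.

By \eqref{Ito}, the drift of $Y$ is $O_\prec(\vt/\eta)$. Its two quadratic variations are $\eta^2W^{1/2}G\CS[GWG^*]G^*W^{1/2}$ and the same expression with $G$ and $G^*$ exchanged. Lemmas \ref{LemT} and \ref{LemW}, applied to $W$ and $\overline W$, show that both are $O_\prec(\|Y\|/\eta_t)$.

Let $D=N^{-\kappa}\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$. Since $h(x,y)\le k(x^{2k-2}+y^{2k-2})$, on a likely event \eqref{trace} is at most
\[
C_kN^{-\kappa/2}\eta_t^{-1}\|D\|\Tr D^{2k-2}\lesssim_k N^{-\kappa/2}\eta_t^{-1}\big(\Tr D^{2k}+(\Tr|D|^d)^2+1\big).
\]
For the last inequality, note that at most $\Tr|D|^d$ eigenvalues exceed $1$ in modulus, and apply the inequalities of H\"older and Young to these. As $\int\rho\,dt/\eta_t\le\log M$, Gronwall's lemma gives $\E\Tr D^{2k}\lesssim_kN^{C_0}$. Since $k$ and $\kappa$ are arbitrary, $\|Y\|\prec1$.
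\end{proof}

\begin{lemma}\label{LemP}
Let $\phi$ be smooth and real, with $|\phi|\le1$ and $|\nabla\phi|\lesssim1/R$ where $R\le Mr$. Then
\[
\|[G(E+i\eta'),\phi]\|\prec r(\eta')/(R\eta').
\]
\end{lemma}

\begin{proof}
We may assume $R\ge r(\eta')$. Use a single frequency $\omega_1=0$. Let $\Gamma=[G_t,\phi]$ and $s=N^\kappa r(\eta')/R\ge1/M$.

The map $\CS$ commutes with left and right multiplication by $\phi$. Expanding $\Gamma\Gamma^*$ and using Lemma \ref{LemT} gives $\CS[\Gamma\Gamma^*]=\CS[ZZ^*]+O_\prec(\vt/\eta)$, where $Z=QG\phi-\phi QG$. The diagonal of $ZZ^*$ is $\|(\phi-\phi(x))G^*f_x\|^2$, which is controlled by Lemmas \ref{LemC}(i) and \ref{LemW}. Moreover $\Gamma^*\Gamma$ is the complex conjugate of $\Gamma\Gamma^*$. Put $\bC=\left(\begin{smallmatrix}0&\Gamma\\\Gamma^*&0\end{smallmatrix}\right)$ and $\mathcal G=\left(\begin{smallmatrix}G&0\\0&G^*\end{smallmatrix}\right)$. With \eqref{mass}, we get on a likely event
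\begin{equation}\label{two}
\|\CS[\bC^2]\|\le o(1)\,s^2/\eta_t,\qquad\|\CS[\mathcal G^*\mathcal G]\|\le(\rho+o(1))/\eta_t.
\end{equation}

By \eqref{Ito}, $\bC$ has drift $O_\prec(\vt\eta^{-2})$ and coefficients $B_y=-(\mathcal Gc_y\bC+\bC c_y\mathcal G^*)$. In the eigenbasis of $\bC$, let $w_{\alpha\alpha'}=\int|\la\psi_\alpha,\mathcal Gc_y\psi_{\alpha'}\ra|^2dy$. Then
\[
\sum_\alpha w_{\alpha\alpha'}\le\|\CS[\mathcal G^*\mathcal G]\|,\qquad\sum_{\alpha'}\mu_{\alpha'}^2w_{\alpha\alpha'}\le\eta_t^{-2}\|\CS[\bC^2]\|.
\]
Fix $\theta\in(0,1)$. For $|x|\le|y|$ we have $h(x,y)\le(1+\theta)y^{2k-2}+C_{k,\theta}x^{2k-2}$. The integral in \eqref{trace} is at most $(1+\theta)\mu_{\alpha'}^2w_{\alpha\alpha'}+(1+\theta^{-1})\mu_\alpha^2w_{\alpha'\alpha}$. So the summand of a pair with $|\mu_\alpha|\le|\mu_{\alpha'}|$ is at most
\[
(1+\theta)^2\mu_{\alpha'}^{2k}w_{\alpha\alpha'}+C_{k,\theta}\big(\mu_\alpha^{2k-2}\mu_{\alpha'}^2w_{\alpha\alpha'}+\mu_{\alpha'}^{2k-2}\mu_\alpha^2w_{\alpha'\alpha}\big).
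\]
By symmetry, the second term of \eqref{trace} is at most
\[
2k(1+\theta)^2\|\CS[\mathcal G^*\mathcal G]\|\Tr\bC^{2k}+C_{k,\theta}\,\eta_t^{-2}\|\CS[\bC^2]\|\Tr\bC^{2k-2}.
\]

Now let $D=\eta_t\bC/s$. Differentiating $\eta_t$ produces the term $-2k\rho\eta_t^{-1}\Tr D^{2k}$, which by \eqref{two} cancels the leading term. We also have $\Tr|D|^l\le\Tr D^{2k}+\Tr|D|^d$ for $d\le l\le2k$. Thus, for large $N$,
\[
\frac d{dt}\E\Tr D^{2k}\le\frac{7k\theta\rho}{\eta_t}\,\E\Tr D^{2k}+N^{C_0}.
\]

It remains to bound $D_0$. An operator of norm at most $1/\eta$ and range $\varrho$ has a commutator with $\phi$ of norm $O(\varrho\|\nabla\phi\|_\infty/\eta)$. To see this, cut it along cubes of side $\varrho$ and subtract a constant from $\phi$ near each cube. Hence (U) shows that $\|D_0\|\le1$ is likely. Gronwall's lemma gives $\E\Tr D^{2k}\lesssim N^{C_0}M^{7k\theta}$. Take $\theta$ and $\kappa$ small and $k$ large.
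\end{proof}

\subsection{End of the induction}

\emph{Proof of (U).} Let $\kappa$ be small and $R=N^{2\kappa}r(\eta')$. Take $\phi$ as in Lemma \ref{LemP}, equal to $0$ on a given unit cube and to $1$ at distance at least $R$ from it. Let $P=[\phi,H]$, so that $[G,\phi]=GPG$. The conclusion of Lemma \ref{LemP} holds at every scale $s\in[\eta',1]$. For $s\ge\eta$, it follows from (U) as at the end of that proof. With $\Pi_s=\one_{|H-E|\le s}$, we get $\|\Pi_sP\Pi_s\|\prec s\,r(s)/R$.

Let $G=G(E+i\eta')$, and decompose dyadically according to the size of $|H-E|+\eta'$. The block of $|G|^{1/2}P|G|^{1/2}$ with sizes $s_1\le s_2\lesssim1$ is
\[
O_\prec\big((s_2/s_1)^{1/2}r(s_2)/R\big)=O_\prec(r(s_1)/R).
\]
The part where $|H-E|>1$ is $O_\prec(\eta'^{-1/2}/R)$ by \eqref{form}. Hence $\||G|^{1/2}P|G|^{1/2}\|\prec N^{-2\kappa}$.

For $\psi=N^\kappa\phi$ we have $e^\psi He^{-\psi}=H+N^\kappa P-|\nabla\psi|^2$, and $|\nabla\psi|^2=o(\eta')$. A Neumann series gives $\|e^\psi Ge^{-\psi}\|\le2/\eta'$ on a likely event. The part of $G$ which goes from the cube to distance $R$ thus has norm at most $2e^{-N^\kappa}/\eta'$. Sum over the cubes.

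\medskip

From now on $\eta'=\eta/M$. Tile $\R$ by intervals $I$ of length $1/\eta$.

\begin{lemma}\label{LemG}
Simultaneously for all $f$, and for all $F$ as in (S),
\[
\Big(\sum_B\|G(E+i\eta')f\|_{L^2(B)}^{q_*}\Big)^{2/q_*}\prec\frac{\|f\|^2}{\eta\eta'},\qquad\sum_I\Big(\sum_B\|\bG_{\eta'}F\|_{L^2(I\times B)}^{q_*}\Big)^{2/q_*}\prec\frac{\|F\|^2}{\eta\eta'}.
\]
\end{lemma}

\begin{proof}
We prove the second bound. The first is the same argument with scalar weights and no time variable. Let $u=\bG_{\eta'}F$. By duality, we must bound $\sum\alpha_{I,B}\|u\|_{L^2(I\times B)}^2$ for all $\alpha\ge0$ such that $\sum_B\alpha_{I,B}^{d/2}\le1$ for each $I$.

Let $\theta\in C_c^\infty(-\pi,\pi)$ equal $1$ on $[0,1]$, and let $\theta_k(t)=\theta(\eta't-k)$. Then $\theta_ku=\bG_{\eta'}F_k$ with $F_k=\theta_kF-i\theta_k'u$, and $\sum_k\|F_k\|^2\lesssim\|F\|^2$. We may therefore treat a single $v=\theta_ku$, viewed as a function of period $2\pi/\eta'$. Its Fourier coefficients are those of $F_k$, multiplied by $G(\omega+i\eta')$ with $\omega\in\eta'\mathbb Z$. The frequencies outside a slightly larger compact subset of $(\frac12,5)$ have a negligible total contribution.

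Fej\'er kernels provide trigonometric polynomials $\varphi_I\ge\one_I$ in $\eta't$, of degree less than $M$, with $\sum_I\varphi_I\lesssim1$. Replace the weight by $\sum\alpha_{I,B}\varphi_I(t)\one_B(x)$, and group the frequencies in blocks of $M$ consecutive ones. Blocks which are not adjacent are orthogonal for this weight, so it suffices to treat one block. On it, the weight acts as a Toeplitz matrix function $W_\alpha\ge0$. This function is sparse, since H\"older's inequality gives $\sum_B\alpha_{I,B}\nu(B)\le\max_B\nu(B)^{2/d}$. Lemma \ref{LemO} therefore gives $\eta\|W_\alpha^{1/2}G_{t_*}\|\prec M^{1/2}$ for each fixed $\alpha$.

It remains to make this uniform in $\alpha$. Round each $\alpha_{I,B}$ down to a multiple of $M^{-2}$. This changes $\eta^2\|W_\alpha^{1/2}G_{t_*}\|^2$ by $O(1)$. A rounded family has $O(M^{d+1})$ nonzero entries, so there are at most $\exp(M^{d+2})$ of them. Let $A$ be the likely event of Lemma \ref{LemC}(i), which does not depend on $\alpha$. By Lemma \ref{Borell}, the probability that $A$ holds and $\eta\|W_\alpha^{1/2}G_{t_*}\|$ exceeds its median on $A$ by $1$ is $O(e^{-1/(4\vt^2)})$. A union bound concludes.
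\end{proof}

\emph{Proof of (R).} Let $u=G(E+i\eta')f$. Then $u=G(E+i\eta)f_1$ with $f_1=f-i(\eta-\eta')u$. By (U) and \eqref{Cacc}, the operator $G(E+i\eta):L^2\to L^q$ has range $N^\kappa r$ up to a negligible error, for $2\le q\le q_*$. Apply it near each cube $B$ and sum. Up to a negligible multiple of $\|f\|$,
\[
\|u\|_q\prec\|G(E+i\eta)\|_{2\to q}\,\|f_1\|_{\ell^q_BL^2(B)}.
\]
Let $\theta=d(\frac12-\frac1q)$. Interpolating Lemma \ref{LemG} with $\|u\|\le\|f\|/\eta'$ gives $\|f_1\|_{\ell^qL^2}\prec M^{1-\theta/2}\|f\|$. For $q=q_*$ and $q=q_1$, this is exactly the growth allowed by (R).

\emph{Proof of (S).} Likewise $u=\bG_{\eta'}F=\bG_\eta F_1$ with $F_1=F-i(\eta-\eta')u$. Insert a smooth cutoff $\chi(\omega)$ equal to $1$ on the time spectrum of $F$. The kernel $\int e^{-i\omega t}\chi(\omega)G(\omega+i\eta)\,d\omega$ has norm $O_k(N^{C_0}\la\eta t\ra^{-k})$ from $L^2$ to $L^{q_0}$, by integration by parts. Its spatial range is controlled by (U). Up to a negligible error, each cell $I\times B$ thus interacts with only $O(N^{(d+1)\kappa})$ cells. Property (S) at the scale $\eta$ gives
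\[
\|u\|_{q_0}\prec\eta^{-1/2}\big(\|F\|+\eta\|u\|_{\ell^{q_0}_{I,B}L^2(I\times B)}\big).
\]
The norm of $u$ in $\ell^2_I\ell^{q_*}_BL^2$ is $O_\prec((\eta\eta')^{-1/2}\|F\|)$ by Lemma \ref{LemG}. So is its norm in $\ell^\infty_I\ell^2_BL^2$, because Duhamel's formula gives $\sup_t\|u(t)\|\le\eta'^{-1/2}\|F\|$. H\"older's inequality, with weights $\frac d{d+2}$ and $\frac2{d+2}$, gives the same bound in $\ell^{q_0}_{I,B}L^2$. Hence $\|u\|_{q_0}\prec\eta'^{-1/2}\|F\|$. This completes the proof of Proposition \ref{Main}.\qed

\section{Strichartz inequalities on full space}\label{SecS}

\begin{proof}[Proof of Theorem A]
By the resolvent identity, passing from the last scale of Proposition \ref{Main} to $\eta=N^{-2}$ costs a factor $O(N^{\tau+\delta})$. Since $\tau$ and $\delta$ are arbitrarily small, (R) and (S) hold at $\eta=N^{-2}$. They also hold for $E\in[-5,-\frac12]$, where $\|G\|_{2\to q}\prec1$ for $2\le q\le q_*$ by \eqref{J}.

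For $\eps\le N^{-2}$, the operator on $\T$ with density $S_0$ and $e=c_\eps/N^2$ is admissible, by Proposition \ref{PropH}. By Lemma \ref{Loc}(ii), it agrees on $B(0,L/4)$ with the rescaled $\CH_\eps$, up to a negligible potential. Apply the resolvent on $\R^d$ to $f$, and the resolvent on $\T$ to $\one_{B(0,L/4)}f$. By Lemma \ref{Loc}(i), the two results differ on $B(0,L/8)$ by a negligible multiple of $\|f\|$, in $L^2\cap L^{q_*}$.

Return to the original variables. For $B_N=B(0,N^{\ell-2})$ and $\frac34N^2\le|\omega|\le\frac92N^2$, we obtain
\[
\|\one_{B_N}(\CH_\eps-\omega-i)^{-1}\|_{2\to q_*}\prec1,\qquad\|\one_{B_N}(\CH_\eps-\omega-i)^{-1}\|_{2\to q_1}\prec N^{-\frac a{d+1}},
\]
as well as $\|\one_{B_N}(\CH_\eps-i\partial_t-i)^{-1}\|_{2\to q_0}\prec1$ on these time frequencies. These norms are lower semicontinuous under strong resolvent convergence, so Fatou's lemma gives the same bounds for $\CH$. By the Borel--Cantelli lemma, they hold almost surely for all large dyadic $N$, with a factor $N^\kappa$.

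Take a Schwartz function $\theta\ge\one_{[0,1]}$ with $\hat\theta$ supported in $[-1,1]$. Then
\[
(\CH-i\partial_t-i)\big(\theta e^{-it\CH}P_Nf\big)=-i(\theta'+\theta)e^{-it\CH}P_Nf,
\]
and the time frequencies of this function lie in the range above. Outside $B_N$, and for small $N$, we use \eqref{Sob} instead. It loses a fixed power of $N$, which the weight absorbs outside $B_N$ if $\ell$ is large. This gives, for every $\kappa>0$,
\begin{equation}\label{dyad}
\|\jx^{-\kappa}e^{-it\CH}P_Nf\|_{L^{q_0}([0,1]\times\R^d)}\lesssim N^\kappa\|f\|,\qquad\|\jx^{-\kappa}(\CH-\omega-i)^{-1}\|_{2\to q_*}\lesssim\la\omega\ra^\kappa.
\end{equation}
Summing over $N$ proves \eqref{Str}. The second bound controls $\jx^{-\kappa}\one_{[k,k+1)}(\CH)$. Summing over $|k|\le4|z|$, and using \eqref{Sob} for the rest of the spectrum, proves \eqref{KRS}.

Finally, the $L^{q_1}$ bound, Plancherel's theorem in time and H\"older's inequality give, for all $R\ge1$,
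\[
\|e^{-it\CH}P_Nf\|_{L^2([0,1]\times B(0,R))}\lesssim\min\big(1,RN^{-\frac a{2d+2}}\big)\|f\|\le\big(RN^{-\frac a{2d+2}}\big)^{\kappa/2}\|f\|.
\]
Here we assume $\kappa<1$. Interpolate with \eqref{dyad}, used with an exponent much smaller than $\kappa$. For $q<q_0$, this bounds the norm in $L^q([0,1]\times B(0,R))$ by $R^{2\kappa/3}N^{-\kappa'}\|f\|$ for some $\kappa'>0$. Summing over dyadic $N$ and $R$ proves \eqref{Str0}.
\end{proof}

\section{Uniqueness of energy solutions}\label{SecU}

Theorem A does not contain the pairs with $p<q$ which are used in Kato's uniqueness argument \cite{Kato}. We first show that energy solutions have enough integrability for the diagonal pair to suffice.

\begin{proposition}\label{PropI}
Let $u$ be an energy solution on $[0,T]$ and let $2\le s<\frac{2(d+2)}{d-2}$. For some $\kappa=\kappa(s)>0$, the integral $\iint\jx^\kappa|u|^s$ is bounded in terms of $T$, the noise and $\|u\|_{L^\infty\CD_\mu}$.
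\end{proposition}

\begin{proof}
For $0<\sigma\le2$, consider the statement
\begin{equation}\label{Hs}
\|\jx^{-\kappa}P_Nu\|_{L^{q_0}_{t,x}}^{q_0}\lesssim N^{\sigma-q_0+\kappa}\qquad\text{for all $N$ and all $\kappa>0$}.
\end{equation}
It holds for $\sigma=2$ by \eqref{Sob}, since $\|P_Nu(t)\|\lesssim1/N$. As $\sigma<q_0$, it implies the same bound for $P_{>N}u$. Let $K=N^{(d-2)/2}$. By \eqref{Sob} we have $\jx^{-\kappa}|P_{\le N}u|\lesssim K$. Hence the set where $\jx^{-\kappa}|u|>CK$ has measure $O(N^{\sigma-d-2+\kappa})$. Interpolating with the bound on $\jx^\mu u$, we get
\begin{equation}\label{Ls}
\iint\jx^{\kappa(s)}|u|^s\lesssim1\qquad\text{for }2\le s<s_\sigma=\tfrac{2(d+2-\sigma)}{d-2}.
\end{equation}
It therefore suffices to lower $\sigma$ in \eqref{Hs}, by an amount which is bounded below on compact subsets of $(0,2]$. The symbol $\lessapprox$ allows an arbitrarily small power of $N$, obtained by taking $s$ close to $s_\sigma$ and then $\kappa$ small.

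\emph{Time differences.} Let $h=N^{-2}$. The interval $[T-h,T]$ contributes $O(N^{-q_0})$ to \eqref{Hs} by \eqref{Sob}, so we work on $[0,T-h]$. Set $v(t)=u(t+h)-u(t)$. Since $\partial_tu$ is bounded in the dual of $D(|\CH|^{1/2})$, we have $\|v(t)\|\lesssim1/N$. With $U=\max(|u(t)|,|u(t+h)|)$,
\[
|(i\partial_t-\CH)v|\lesssim|v|+W|v|+Z,\qquad W=U^{m-1}\one_{1<U\le K},\qquad Z=U^m\one_{U>K}.
\]
Write $K^{m-1}=N^{2-b}$, where $b>0$ since $m$ is subcritical. By \eqref{Ls},
\begin{equation}\label{three}
\iint(\jx^{2\kappa}W)^{\frac{d+2}2}+N^{1+\frac d2}\iint\jx^\kappa Z+\iint U^{2m}\one_{U\le K}\lessapprox1+N^{\sigma-b}.
\end{equation}
Given $\delta>0$, we can thus split the time interval into $n\lessapprox n_0:=N^{\delta(d+2)/2}(1+N^{\sigma-b})$ pieces $I$ on which
\[
\|\jx^{2\kappa}W\|_{L^{(d+2)/2}(I\times\R^d)}\le N^{-\delta},\qquad N^{d/2}\|\jx^\kappa Z\|_{L^1(I\times\R^d)}\le N^{-1}.
\]
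Let $\chi$ be a bounded function supported in $(-4N^2,4N^2)$, and apply $\chi(\CH)$ to Duhamel's formula on $I$. The terms $|v|$ and $Z$ are estimated in $L^1_tL^2_x$, the second by the dual of \eqref{Sob}. For the term $W|v|$ we use \eqref{dyad}, its dual and the Christ--Kiselev lemma \cite{CK}. This gives
\[
\|\jx^{-\kappa}\chi(\CH)v\|_{L^{q_0}(I\times\R^d)}\lessapprox N^{-1}+N^{-\delta}\|\jx^{-\kappa}v\|_{L^{q_0}(I\times\R^d)}.
\]
Raise this to the power $q_0$ and sum over $I$. On the right side, $P_{>N}v$ is bounded by \eqref{Hs}, and $P_{\le N}v$ is absorbed by first choosing $\chi(\CH)=P_{\le N}$. For every $\chi$, we obtain
\begin{equation}\label{v}
\|\jx^{-\kappa}\chi(\CH)v\|_{q_0}^{q_0}\lessapprox N^{-q_0}(n_0+N^{\sigma-\delta q_0}).
\end{equation}

\emph{Back to $u$.} The operator $\chi(\CH)=(e^{-ih\CH}-1)^{-1}P_N$ is bounded uniformly in $N\ge2$. Duhamel's formula gives
\[
P_Nu=\chi(\CH)v+\varrho,\qquad\varrho(t)=i\chi(\CH)\int_0^he^{-i(h-t')\CH}F(u(t+t'))\,dt'.
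\]
Let $g(t)=N^{-1}\|P_NF(u(t))\|$, which is $O(1)$. By \eqref{Sob}, $\|\jx^{-\kappa}\varrho\|_{q_0}^{q_0}\lesssim N^{2-q_0}\int g^{q_0}$. Splitting $F(u)$ at $|u|=K$ and using $g\lesssim1$ gives
\[
g^{q_0}\lesssim N^{-2}\int|u|^{2m}\one_{|u|\le K}\,dx+N^{\frac d2-1}\int\jx^\kappa|u|^m\one_{|u|>K}\,dx.
\]
So $\int g^{q_0}\lessapprox N^{-2}(1+N^{\sigma-b})$ as in \eqref{three}, and $\varrho$ obeys the bound \eqref{v}. Hence \eqref{Hs} holds with $\sigma$ replaced by
\[
\max\big(\sigma-\delta q_0,\ \tfrac{d+2}2\delta+(\sigma-b)_+\big).
\]
The choice $\delta=\min(\sigma,b)/(d+2)$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem B]
Existence, with a bound in $\CD_\mu$ on $[-T,T]$ in terms of $\|u_0\|_{\CD_\mu}$, is Proposition \ref{PropE}. Let $u_1,u_2$ be energy solutions. Set $v=u_1-u_2$, $U=\max(|u_1|,|u_2|)$ and $W=U^{m-1}\one_{U>1}$. Choose $q<q_0$ so close to $q_0$ that $(m-1)\frac q{q-2}<\frac{2(d+2)}{d-2}$. By Proposition \ref{PropI}, $\jx^{2\kappa}W\in L^{q/(q-2)}_{t,x}$ for small $\kappa$.

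For an interval $I=[t_0,t_1]$ of length at most $1$, let $X_I=\|v\|_{L^\infty(I,L^2)}+\|\jx^{-\kappa}v\|_{L^q(I\times\R^d)}$, which is finite. The inequality \eqref{Str0}, its dual and the Christ--Kiselev lemma give
\[
X_I\lesssim\|v(t_0)\|+\big(|I|+\|\jx^{2\kappa}W\|_{L^{q/(q-2)}(I\times\R^d)}\big)X_I.
\]
A subdivision of $[-T,T]$ yields uniqueness and the Lipschitz bound.

Mass is conserved in the limit. Proposition \ref{PropE} gives $\CE(u(t))\le\CE(u_0)$. By uniqueness we may start again from time $t$, which gives the reverse inequality. It follows that $t\mapsto\la u,\CH u\ra$ is continuous. Since $u$ is weakly continuous in $\CD_\mu$, the quadratic form of $\CH$ at $u(t)-u(t')$ tends to $0$ as $t'\to t$. The inequality \eqref{coer}, with $\mu/2$ in place of $\mu$, passes to $\CH$ by Proposition \ref{PropE}(i). It gives continuity in $D(|\CH|^{1/2})$.
\end{proof}

\begin{proposition}
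Let $u_\eps$ be regularized solutions such that $\CE_\eps(u_\eps(0))$ and $\|\jx^\mu u_\eps(0)\|$ are tight, and $u_\eps(0)\to u_0$ in $L^2$ in probability. Then $u_\eps$ converges in probability in $C([-T,T],L^2)$ to the energy solution with initial data $u_0$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence $\eps_n\to0$ along which the distance exceeds some $\delta>0$ with probability at least $\delta$. After extraction, the data and the operators converge almost surely. By tightness, on an event of positive probability, there is a further subsequence along which the distance exceeds $\delta$ while $A_{\eps_n}$, the energies and the weighted norms stay bounded. This contradicts Proposition \ref{PropE}(ii) and uniqueness.
\end{proof}

\appendix

\section{Stochastic bounds and renormalization}\label{AppA}

\begin{lemma}\label{Borell}
Let $\PP(A)\ge\frac12$, and let $F$ be a real random variable with $|F(w+k)-F(w)|\le\sigma\|k\|$ whenever $w$ and $w+k$ lie in $A$. If $\bar F$ is a median of $F$ conditioned on $A$, then $\PP(A\cap\{|F-\bar F|>\sigma t\})\lesssim e^{-t^2/4}$.
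\end{lemma}

\begin{proof}
The sets $A\cap\{F\le\bar F\}$ and $A\cap\{F\ge\bar F\}$ have probability at least $\frac14$. By the Gaussian isoperimetric inequality \cite{Bor}, $w$ is within $L^2$ distance $t$ of both, except with probability $O(e^{-t^2/4})$.
\end{proof}

\begin{proposition}\label{PropX}
Let $0<\eps\le1$ and let $V$ have an even density $S\le S_0$. Suppose that $\|J_0V\|_\infty\prec\lambda_1$ with $\lambda^2\le\lambda_1\le\lambda$; this always holds for $\lambda_1=\lambda$. There are a constant $e(V)$ and a smooth random field $X$ such that $H=-\Delta+V-e(V)$ satisfies
\[
He^X=-Xe^X,\qquad\|X\|_\infty\prec\lambda_1,\qquad\|J-J_0+J_0VJ_0\|\prec\lambda\lambda_1.
\]
The bounds \eqref{J} and \eqref{form} hold, and $|\inf{\rm spec}\,H|\prec\lambda$. In particular $|e(V)-e(V')|\prec\lambda+\|V-V'\|_\infty$ for any two such fields.
\end{proposition}

\begin{proof}
Let $Y=Y(V)$ solve the viscous Hamilton--Jacobi equation
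\[
Y-\Delta Y-|\nabla Y|^2=-V\qquad\text{on }\T.
\]
The maximum principle gives $\|Y(V)-Y(V')\|_\infty\le\|V-V'\|_\infty$, hence also $\|\nabla Y\|_\infty\le\|\nabla V\|_\infty$. So there is a unique smooth solution, by the continuity method.

\emph{A Lipschitz bound.} Let $L_b=b-\dv b\nabla$. For fixed $1<s<\infty$, the operator $J_0$ is bounded from $W^{-1,s}$ to $W^{1,s}$, uniformly in $L$. If $\|b-1\|_\infty$ is small, a Neumann series gives
\begin{equation}\label{Mey}
\|L_b^{-1}-J_0\|_{W^{-1,s}\to W^{1,s}}\lesssim\|b-1\|_\infty.
\end{equation}
Let $Y'=Y(V+h)$ with $h=S^{1/2}(D)k$. Subtracting the two equations gives
\[
L_b(Y'-Y)=-bh,\qquad b=\exp\big(Y+Y'-Y(0)-Y'(0)\big).
\]
For $s=\frac d{1-a}$ and $p=\frac d{2-a}$, we have $L^p\subset W^{-1,s}$ and $W^{1,s}\subset C^a$. The Sobolev embedding gives $\|h\|_p\lesssim\lambda\|k\|$, as in \eqref{CM}. Hence there is $\delta_0>0$ such that, whenever $\osc Y\le\delta_0$ and $\osc Y'\le\delta_0$,
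\begin{equation}\label{LipY}
\|Y'-Y\|_{C^a}\lesssim\lambda\|k\|,\qquad\|Y'-Y+J_0h\|_{C^a}\lesssim\lambda(\osc Y+\osc Y')\|k\|.
\end{equation}

\emph{Bootstrap.} Let $A=\{\osc Y\le\delta_0\}$, and suppose that $\PP(\osc Y\le\delta_0/2)\ge\frac12$. By \eqref{LipY} and continuity along segments, $A$ contains all shifts of the latter event by $\|k\|\le(C\lambda)^{-1}$. Isoperimetry shows that $A$ is likely.

Apply Lemma \ref{Borell} to $Y(x)-Y(y)$, with $\sigma\lesssim\lambda\min(1,|x-y|^a)$. The point reflection which exchanges $x$ and $y$ preserves $A$ and the law of $V$, so $0$ is a conditional median. Dudley's chaining bound then gives $\osc Y\prec\lambda$. In particular $\PP(\osc Y\le\delta_0/4)\ge\frac34$ for $N$ large, uniformly in $\eps$ and $S$.

Apply this implication to $\theta V$ with $0\le\theta\le1$. Its assumption holds at $\theta=0$, and $\|Y(\theta V)-Y(\theta'V)\|_\infty\le|\theta-\theta'|\|V\|_\infty$. It therefore propagates to $\theta=1$ in finitely many steps, and $\osc Y\prec\lambda$.

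\emph{Second order.} Let $-e(V)$ be a median of $Y(0)+J_0V(0)$, and set $X=Y+e(V)$. Then $He^X=-Xe^X$. Repeat the concentration argument for $Y+J_0V$ on the event $\osc Y\le N^\kappa\lambda$, using the second bound of \eqref{LipY}. This gives $\|X+J_0V\|_\infty\prec\lambda^2$, hence $\|X\|_\infty\prec\lambda_1$. One more repetition gives $\|X+J_0V\|_\infty\prec\lambda\lambda_1$.

\emph{The operator.} With $b=e^{2X}$ and $u=e^Xv$, we have
\[
\la u,Hu\ra=\int b\,(|\nabla v|^2-X|v|^2),\qquad J=e^X(L_b-bX)^{-1}e^X.
\]
Together with \eqref{Mey}, these identities give \eqref{J}, \eqref{form} and the bound on the spectrum. The right side of the second identity is an analytic function of $X\in L^\infty$ near $0$, with values in bounded operators on $L^2$. Its linear part is $J_0((1-\Delta)X)J_0$. Substituting $X=-J_0V+O_\prec(\lambda\lambda_1)$ gives the expansion of $J$.
\end{proof}

\section{Locality and construction of $\CH$}\label{AppB}

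We take for the white noise on $\T$ the restriction of a white noise on $\R^d$ to the centred fundamental cube.

\begin{lemma}\label{Loc}
Let $H=-\Delta+V-e$ with $V$ as in Proposition \ref{PropX} and $|e-e(V)|\le1$. Let $|\re z|\le10$ and $\eta=|\im z|\ge N^{-2}$.

(i) On the likely event $\|X\|_\infty\le1$, if $(H-z)u=g$ near the support of a real Lipschitz function $\phi$, then
\begin{equation}\label{Cacc}
\|\phi u\|+\|\phi u\|_{q_*}+\|\phi\nabla(e^{-X}u)\|\lesssim(1+\eta^{-1})(\|u\nabla\phi\|+\|\phi g\|).
\end{equation}
Consequently, if $u$ is polynomially bounded and $g$ is negligible in $L^2(\Omega)$, then $u$ is negligible in these three norms at distance $N^\kappa(1+\eta^{-1})$ from the complement of $\Omega$.

(ii) If $S=S_0$ or $H$ is admissible, the fields with density $S$ on $\T$ and on $\R^d$ differ by a negligible function on $B(0,L/4)$.

(iii) Let $H$ be admissible and let $O$ be a rotation. There is a coupling with a copy $\widetilde H$ of $H$ such that $\widetilde G(g\circ O)-(Gg)\circ O$ is negligible, whenever $g$ is polynomially bounded and is negligible outside $B(0,N)$. Both terms are negligible outside $B(0,N^3)$.
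\end{lemma}

\begin{proof}
(i) The function $v=e^{-X}u$ satisfies $-\dv(b\nabla v)-b(X+z+e-e(V))v=e^Xg$. Test against $\phi^2v$, and let $D=\|u\nabla\phi\|+\|\phi g\|$. The real part gives $\|\phi\nabla v\|\lesssim\|\phi u\|+D$. The imaginary part then gives $\eta\|\phi u\|^2\lesssim(\|\phi u\|+D)D$. With the Sobolev embedding, this proves \eqref{Cacc}. Iterating with nested cutoffs gains a factor $N^{-\kappa}$ each time.

(ii) The kernel of $S^{1/2}(D)$ and its gradient decay faster than any power for $|x|\ge N^2$, uniformly in $\eps$.

(iii) Rotate the white noise on $\R^d$, then use (ii) and (i).
\end{proof}

We use the following result of Matsuda and van Zuijlen \cite{MvZ}. It covers white noise on $\R^3$, and Gaussian noises whose covariance is smooth away from the origin with a singularity of type $|x|^{-\alpha}$, $\alpha<\min(d,4)$. In our case $\alpha=4-2a$. \emph{There are constants $c_\eps$ such that, on every bounded domain, $-\Delta+\xi_\eps-c_\eps$ with Dirichlet conditions converges in probability in the norm resolvent sense. The limit is self-adjoint with discrete spectrum, and the eigenvalues converge in probability.}

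\begin{proposition}\label{PropH}
For $V$ with density $S_0$, we have $|c_\eps/N^2-e(V)|\prec\lambda$, uniformly for small $\eps$. The operators $\CH_\eps$ converge in probability, in the strong resolvent sense, to a self-adjoint operator $\CH$ on $L^2(\R^d)$ which satisfies \eqref{Sob}. For each $\kappa>0$, there is a tight family $A_\eps$ such that $\CH_\eps\ge-A_\eps\jx^\kappa$ and $\CH_\eps$ satisfies \eqref{Sob} with $A=A_\eps$.
\end{proposition}

\begin{proof}
Consider the first Dirichlet eigenvalue on the unit cube, which has side $N$ after rescaling. For $-\Delta+V-e(V)$ it is $O_\prec(\lambda)$, by the formula for the quadratic form in Proposition \ref{PropX}. For $-\Delta+V-c_\eps/N^2$ it is $O(N^{-2})$ with probability at least $\frac12$, by \cite{MvZ} and Lemma \ref{Loc}(ii). The difference of the two is deterministic, which proves the first claim.

The potential of $\CH_\eps$ is smooth and subquadratic, so $\CH_\eps$ is essentially self-adjoint on $C_c^\infty$. Let $f\in C_c^\infty$ and $|y|\ge1$. Compare $y(\CH_\eps-iy)^{-1}f$ with its Dirichlet analogue on the cube of side $N^{\ell-1}$. Both have norm at most $\|f\|$. After rescaling, Lemma \ref{Loc} shows that their difference is negligible on $B(0,L/8)$, and that each is negligible for $L/16\le|x|\le L/8$. Testing the equation with a cutoff and taking imaginary parts bounds the mass beyond this annulus by the flux through it, which is also negligible. The two functions are thus negligibly close in $L^2$, uniformly in $\eps$ and $y$.

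By \cite{MvZ}, it follows that $(\CH_\eps-iy)^{-1}f$ converges in probability. The same comparison shows that $-iy$ times the limit tends to $f$ as $y\to\infty$. The limiting pseudo-resolvent therefore has dense range. By the Trotter--Kato theorem \cite[Theorem VIII.22]{RS}, it is the resolvent of a self-adjoint operator $\CH$.

Now let $N$ be dyadic and $B_N=B(0,N^{\ell-2})$. On a likely event, $\CH_\eps\ge-N^2$ on functions supported in $B_N$. On the same event,
\[
\|\one_{B_N}(1+i\CH_\eps/N^2)^{-d}\|_{2\to\infty}\lesssim N^{d/2}.
\]
Indeed, after rescaling and the exponential transform, the operator is in divergence form with uniformly elliptic bounded coefficients. The interior estimates of De Giorgi and Stampacchia on unit balls then lower the inverse Lebesgue exponent by $1/d$ at each application of the resolvent.

Both bounds hold for all dyadic $N\ge N_\eps$, where the family $N_\eps$ is tight. On a ball of radius $R$, use them at a dyadic scale comparable to $\max(N,N_\eps,R^{1/(\ell-2)})$, with $\ell$ large. This gives the first bound in \eqref{Sob}. With a dyadic partition of unity and the IMS formula, it also gives the lower bound on $\CH_\eps$. The resolvent bound passes to $\CH$ by Fatou's lemma.

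The second bound in \eqref{Sob} follows from the first by the argument of Chemin and Xu \cite{CX}. If $\|\la\CH\ra^{1/2}u\|\le1$, then $\jx^{-\kappa}|P_{\le N}u|\le CN^{(d-2)/2}$. The set where $\jx^{-\kappa}|u|>2CN^{(d-2)/2}$ thus has measure $O(N^{2-d}\|P_{>N}u\|^2)$. Hence $\|\jx^{-\kappa}u\|_{q_*}^{q_*}\lesssim1+\sum_NN^2\|P_{>N}u\|^2\lesssim1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDH1} A. Black, R. Drogin, F. Hern\'andez, \emph{Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem{BDH2} A. Black, R. Drogin, F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.
\bibitem{Bor} C. Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. 30 (1975).
\bibitem{Buc} A. Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. 319 (2001).
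\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{CX} J.-Y. Chemin, C.-J. Xu, \emph{Inclusions de Sobolev en calcul de Weyl--H\"ormander et champs de vecteurs sous-elliptiques}, Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997).
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{DRTV} A. Debussche, R. Liu, N. Tzvetkov, N. Visciglia, \emph{Global well-posedness of the 2D nonlinear Schr\"odinger equation with multiplicative spatial white noise on the full space}, Probab. Theory Related Fields 189 (2024).
\bibitem{DW} A. Debussche, H. Weber, \emph{The Schr\"odinger equation with spatial white noise potential}, Electron. J. Probab. 23 (2018).
\bibitem{DJZ} F. C. De Vecchi, X. Ji, I. Zachhuber, \emph{Stochastic Hartree NLS in 3d coming from a many-body quantum system with white noise potential}, arXiv:2505.01157.
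\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, \emph{Delocalization and diffusion profile for random band matrices}, Comm. Math. Phys. 323 (2013).
\bibitem{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. 200 (2008).
\bibitem{Ess} C.-G. Esseen, \emph{On the concentration function of a sum of independent random variables}, Z. Wahrsch. Verw. Gebiete 9 (1968).
\bibitem{FMM} L. Ferdinand, S. Mackowiak, A. Minguella, \emph{Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime}, arXiv:2610.05391.
\bibitem{GUZ} M. Gubinelli, B. Ugurcan, I. Zachhuber, \emph{Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions}, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).
\bibitem{HL} M. Hairer, C. Labb\'e, \emph{A simple construction of the continuum parabolic Anderson model on $\R^2$}, Electron. Commun. Probab. 20 (2015).
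\bibitem{HsL} Y.-S. Hsu, C. Labb\'e, \emph{Construction and spectrum of the Anderson Hamiltonian with white noise potential on $\R^2$ and $\R^3$}, Probab. Math. Phys. 7 (2026).
\bibitem{Kato} T. Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 46 (1987).
\bibitem{KRS} C. Kenig, A. Ruiz, C. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987).
\bibitem{MvZ} T. Matsuda, W. van Zuijlen, \emph{Anderson Hamiltonians with singular potentials}, arXiv:2211.01199.
\bibitem{MZ} A. Mouzard, I. Zachhuber, \emph{Nonlinear Schr\"odinger equations with spatial white noise potential on full space for $d\le3$}, arXiv:2604.15226.
\bibitem{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026).
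\bibitem{RS} M. Reed, B. Simon, \emph{Methods of modern mathematical physics I}, Academic Press, 1980.
\bibitem{vSW} P. von Soosten, S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).
\bibitem{YY} F. Yang, J. Yin, \emph{Delocalization and bulk universality for finite-volume Anderson models at weak disorder}, arXiv:2612.36895.
\bibitem{Zac} I. Zachhuber, \emph{Strichartz estimates and low-regularity solutions to multiplicative stochastic NLS}, arXiv:1911.01982.
\end{thebibliography}
\end{document}
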